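\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem*{defn*}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\E}{\mathbb E_\infty}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\et}{\mathrm{et}}
\newcommand{\Def}{\textbf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
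\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\ord}{ord}

\title{Power operations and complex hyperbolic uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the construction of topological automorphic forms. Let $R$ be a connective $\E$-ring spectrum whose homotopy ring is finitely generated over $\Z_p$, finite in degree zero, and even and smooth away from the irrelevant ideal. If $R$ has finite height $n\ge3$, then in large degrees its complexified homotopy ring is a ring of automorphic forms for $U(n-1,1)$. The method is to recover a $p$-divisible group from completed power operations, which is possible at heights greater than $1$, and to show that its period map is governed by an algebraic differential equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

After $K(h)$-localization, the power operations on an $\E$-ring spectrum have a purely algebraic theory. It was set up by Rezk \cite{Rez09}, following Ando, Hopkins, and Strickland \cite{AHS04}, and Barthel and Frankland \cite{BF15} showed that it is compatible with completion. At height $1$ it is the theory of $\theta$-rings, which is very flexible: on a torsion-free ring, any lift of Frobenius will do. Much less is known about which rings can carry the operations of greater height.

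This question is most pressing for the higher analogues of $ku$ and $tmf$. Behrens and Lawson \cite{BL10} constructed such analogues at every height $n$, the spectra of topological automorphic forms, by applying Lurie's theorem \cite{Dav} to Shimura varieties for $U(n-1,1)$. The Shimura varieties enter only as a supply of $p$-divisible groups. They are hard to compute with, and it is natural to look for substitutes \cite{Law10}. Earlier work on this problem examines prescribed candidates. Hill--Lawson \cite{HL10} and Lawson--Naumann \cite{LN12} found $\E$-structures on $BP\langle2\rangle$ at the primes $3$ and $2$, while Lawson \cite{Law18} and Senger \cite{Sen} ruled them out on $BP\langle n\rangle$ for $n\ge4$.

Our goal is to show that, from height $3$ on, unitary groups cannot be avoided. We work with the following class of spectra.

\begin{defn*}
Let $R$ be a connective $\E$-ring spectrum such that $\pi_*R$ is a finitely generated $\Z_p$-algebra, $\pi_0R$ is a finite $\Z_p$-module, and $\Proj\pi_{2*}R$ is connected. We call $R$ \Def{smooth} if $\pi_*R[f^{-1}]$ is concentrated in even degrees and smooth over $\Z_p$ for every $f$ of positive even degree. The \Def{height} of $R$ is the supremum of the heights of the formal groups of the $R[f^{-1}]$ at points of characteristic $p$.
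\end{defn*}

Any $\E$-ring spectrum with homotopy ring $\Z_p[y_1,\dots,y_m]$, the $y_i$ of positive even degree, is smooth. So is the connective cover of the spectrum of topological automorphic forms on a component of a compact Shimura variety of sufficiently small level. The latter gives examples of every height at every prime.

For a lattice $\Gamma\subset U(n-1,1)$, let $\mathcal A_j(\Gamma)$ be the space of automorphic forms of weight $j$. These are the $\Gamma$-invariant holomorphic functions on the cone of negative vectors in $\C^{n-1,1}$ that are homogeneous of degree $-j$. Fix an isomorphism $\overline\Q_p\cong\C$. Our main theorem holds at all primes.

\begin{thmA}
Let $R$ be smooth of finite height $n\ge3$. There are lattices $\Gamma_1,\dots,\Gamma_r\subset U(n-1,1)$, one for each component of $\Proj(\pi_{2*}R\otimes_{\Z_p}\C)$, and multiplicative isomorphisms
\[
\pi_{2j}R\otimes_{\Z_p}\C\;\cong\;\prod_{i=1}^r\mathcal A_j(\Gamma_i)\qquad(j\gg0).
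\]
If $\pi_{2*}R$ is a normal domain, this holds for all $j$.
\end{thmA}

The $K(n)$-localization of $R$ carries a ring automorphism $\Psi$, the normalized power operation for the $p$-torsion subgroup. Our second theorem shows that a condition on this single operation leads from lattices to Shimura varieties.

\begin{thmB}
Suppose in addition that $\Psi$ preserves the subgroup $\pi_{2j}R\subset\pi_{2j}L_{K(n)}R$ for $j\gg0$. Then the images of the $\Gamma_i$ in $PU(n-1,1)$ are arithmetic.
\end{thmB}

This applies whenever $L_{K(n)}R$ is a product of higher real $K$-theories $E_n^{hF}$, with $E_n$ formed from the Honda formal group over $\F_{p^n}$, because $\Psi$ is then the identity. Bounds on the covolumes of lattices now become statements about ring spectra.

\begin{corC}
Let $R$ be an $\E$-ring spectrum of finite height $n\ge3$ with $\pi_*R=\Z_p[y_1,\dots,y_m]$, the $y_i$ of positive even degree. Then $m=n$, and the degrees of the $y_i$ are bounded by a constant that depends on $n$ but not on $p$. Under the hypothesis of Theorem B, the height $n$ is bounded by an absolute constant.
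\end{corC}

Since $v_i$ has degree $2p^i-2$, this gives a geometric reason for Senger's theorem at large primes. Our results describe the homotopy ring over $\C$ and do not classify the spectra $R$ themselves. We do not claim arithmeticity without the hypothesis of Theorem B.

The proof has three parts. First, we show that the height $n-1$ operations on $R$ come from a $p$-divisible group on a finite ramified cover (Theorem \ref{pdiv}). This is a partial converse to Lurie's theorem, in the spirit of the embedding theorem of Adams and Wilkerson \cite{AW80}. Second, we deduce that the differential equation of the Gross--Hopkins period map \cite{GH94} is algebraic. Third, we use the operations of lower height to control its singularities, after which non-abelian Hodge theory supplies a complete hyperbolic metric.

Several of the ideas have precedents. For curves, the passage from Frobenius correspondences to projective structures is due to Ihara \cite{Iha74} and S.~Mochizuki \cite{Moc96}. The passage from projective structures to ball quotients goes back to Kobayashi and Ochiai \cite{KO80}. We use Simpson's method \cite{Sim88}, which Deng \cite{Den22} adapted to varieties with a smooth boundary. The use of an endomorphism to restrict singularities is modeled on \cite{BH14}.

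\subsection*{Organization}

Section \ref{prelim} collects facts about power operations and the height stratification. The $p$-divisible group is constructed in Section \ref{groups} and the differential equation in Section \ref{period}. Section \ref{proof} contains the proof of Theorem A. Theorem B and Corollary C are deduced in Section \ref{appl}.

\subsection*{Notation and conventions}

We write $\mu$ for the group of roots of unity in $\Z_p$, and $I_t=(p,v_1,\dots,v_{t-1})$. An element of $\pi_{2j}$ has \Def{weight} $j$, and gradings are regarded as $\Gm$-actions. Graded rings are completed degreewise, and differentials of complete rings are continuous. The formal group of an even ring spectrum $S$ is denoted by $\bF$. It lives on $\Spec\pi_*S$, where it has a canonical invariant differential. The letter $E$ denotes a Lubin--Tate spectrum of height $n$ over an algebraically closed field $L$, so that $E_*=W(L)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$, and $\bG$ is its $p$-divisible group. From Section \ref{strata} on, $R$ is smooth of finite height $n\ge3$.

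\section{Preliminaries}\label{prelim}

We recall the description of power operations by isogenies, and then introduce the completions of $R$ on which they act.

\subsection{Power operations and isogenies}

Let $S$ be a $K(t)$-local $\E$-ring spectrum such that $S_*=\pi_*S$ is even, Noetherian, and torsion-free. Then $\bF$ defines a $p$-divisible group of height $t$ on $\Spec S_*$. The scheme $\Sub_r(\bF)$ of its subgroups of order $p^r$ is finite flat over $S_*$, and \'etale once $p$ is inverted. Its ring of functions is $S^*(B\Sigma_{p^r})$ modulo transfers \cite{Str98}.

\begin{prop}\label{ops}
The total power operations define $\Gm$-equivariant maps
\[
\Sub_r(\bF)[1/p]\longrightarrow\Spec S_*[1/p],\qquad(y,H)\longmapsto y/H,
\]
which are integral and continuous on functions of nonnegative weight. They have the following properties.
\begin{enumerate}
\item There is an isogeny $\bF_y\to\bF_{y/H}$ with kernel $H$, which deforms the $r$-fold Frobenius and respects the invariant differentials. For $H\subset H'$ we have $(y/H)/(H'/H)=y/H'$.
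\item They are natural for $\E$-maps $S\to S'$. Here $S'$ may have smaller height, in which case its formal group is the identity component of the pullback of the $p$-divisible group of $S$.
\item For $H=\bF[p]$ the operation is $p^j\Psi$ in weight $j$, where $\Psi$ is a ring endomorphism of $S_*$ with a canonical isomorphism $\Psi^*\bF\cong\bF$. For $f$ of weight $j$,
\[
\Psi(f)\equiv f^{p^t}v_t^{-j}\pmod{I_t}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For algebras over a Lubin--Tate spectrum $E_t$, this description of the operations is \cite[Theorem B]{Rez09}; see also \cite{AHS04,BF15}. The general case follows by descent along $S\to L_{K(t)}(E_t\wedge S)$, which is faithfully flat modulo every power of $I_t$. Part (2) is the naturality of the total power operation. For (3), identify $\bF/\bF[p]$ with $\bF$ by means of $[p]$. Modulo $I_t$, the map $[p]$ is the $t$-fold Frobenius followed by an isomorphism with derivative $v_t$.
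\end{proof}

On $E_*$ the map $\Psi$ is an automorphism, which we denote by $\Psi_E$. We shall also need to know that every isogeny class approaches the ordinary locus, a fact closely related to \cite{Hah}.

\begin{lemma}\label{escape}
Let $\bF$ be a formal group over the integers of a finite extension of $\Q_p$, with reduction of finite height $t\ge2$. As $H$ ranges over its finite subgroups, $v_1(\bF/H)$ takes arbitrarily small positive valuations.
\end{lemma}

\begin{proof}
Normalize $v(p)=1$. The derivative of $\bF\to\bF/H$ has valuation $\sum_{0\ne a\in H}v(a)$. Fix a summand of corank one of the Tate module, and let $K_m$ be its image in $\bF[p^m]$. A point of order $p^j$ has valuation $O(p^{-tj})$, and $K_m$ has at most $p^{(t-1)j}$ such points. The sum for $K_m$ is therefore bounded by a constant $c$ independent of $m$.

The isogeny $\bF/K_m\to\bF/\bF[p^m]$ is a composite of $m$ isogenies of degree $p$, and its derivative has valuation at least $m-c$. So one of the $m$ factors has a derivative of valuation at least $1-c/m$. In the source of that factor, the $p$-torsion points outside the kernel have total valuation at most $c/m$. For large $m$, the Newton polygon of $[p](x)$ shows that this total is the valuation of the coefficient of $x^p$.
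\end{proof}

\subsection{The height stratification}\label{strata}

Let $Y$ be the union of the schemes $\Spec\pi_*R[f^{-1}]$ and let $X=\Proj\pi_{2*}R$. Thus $Y$ is smooth and connected, and $X$ is its quotient by $\Gm$. Let $Z_t\subset X$ be the closed set defined by $I_t$. For $1\le t\le n$, choose $x_t\in\pi_{2*}R$ lifting a high power of $v_t$. Then $Z_t$ is cut out by $p,x_1,\dots,x_{t-1}$. Since $x_n$ has no zero on $Z_n$, the set $Z_n$ is finite.

Put $B_t=\pi_*L_{K(t)}R[x_t^{-1}]$. Derived and ordinary completion agree for Noetherian rings, so $B_t$ is the $I_t$-adic completion of $\pi_*R[x_t^{-1}]$. It is excellent and regular, hence a finite product of domains, which we call its \Def{factors}. By Proposition \ref{ops}(3) and completeness, $\Psi$ is a finite endomorphism of each factor. It is flat because the factor is regular.

\begin{lemma}\label{top}
For every $x\in Z_n$ there is an $\E$-map $R\to E$ carrying the closed point to $x$. The elements $p,v_1,\dots,v_{n-1}$ are regular parameters on $Y$ along the orbit over $x$. The map $\Spec E_*\to Y$ is flat and induces an isomorphism on differentials.
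\end{lemma}

\begin{proof}
Every nonzero $K(n)$-local $\E$-ring spectrum maps to some $E$ \cite[Theorem D]{BSY}. Apply this to the factor of $L_{K(n)}R[x_n^{-1}]$ at $x$. The local ring of $Y$ along the orbit is regular of dimension at most $n$, and our $n$ elements map to regular parameters in $E_*$. So they are regular parameters themselves, and the map is flat. The orbit has coordinate ring $k[w^{\pm1}]$, with $k$ finite and $w$ of weight dividing $p^n-1$. That weight is prime to $p$, which gives the last claim.
\end{proof}

Fix one such map for each $x\in Z_n$. By the lemma, $X$ has relative dimension $n-1$. The ring $M=\Gamma(Y,\cO)$ is a normal domain, finite over the polynomial ring $\Z_p[x_1,\dots,x_n]$. It agrees with $\pi_{2*}R$ in large weights, and in all weights if $\pi_{2*}R$ is a normal domain.

Each irreducible component of $Z_t$ has dimension at least $n-t$. Cutting it by $x_t,\dots,x_{n-1}$ shows that it has dimension exactly $n-t$ and contains a point of $Z_n$. Put
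\[
B'_t=\pi_*L_{K(t)}E=E_*[v_t^{-1}]^\wedge_{I_t}.
\]
Each point of $Z_n$ gives a map $B_t\to B'_t$ compatible with power operations. By Lemma \ref{top}, this map is flat and is formally smooth at the maximal homogeneous ideals. It is therefore regular, by Andr\'e's localization theorem \cite{And74}. Every factor of $B_t$ embeds in one of the domains $B'_t$, and every generic point of $\Spec B_t/I_t$ lies in the image of one of the $\Spec B'_t$.

\section{From power operations to $p$-divisible groups}\label{groups}

In this section $h=n-1\ge2$, $q=p^h$, $I=I_h$, and $B$ is a factor of $B_h$. We write $B'$ for any of the rings $B'_h$ in which $B$ embeds. Over $B'$ there is an extension $0\to\bF\to\bG\to\bG^\et\to0$ with $\bG^\et$ of height one. We will show that it spreads out over a finite cover of $B$.

Consider a $\Gm$-equivariant $p$-divisible group of dimension one over a formally smooth graded base, with an invariant differential of weight $-1$. That differential is a section $e$ of the Dieudonn\'e module $\mathbb D$, which carries a flat connection $\nabla$. We call the group \Def{versal} if
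\begin{equation}\label{KS}
T\longrightarrow\mathbb D,\qquad\xi\longmapsto\nabla_\xi e
\end{equation}
is an isomorphism, where $T$ is the tangent bundle. By Grothendieck--Messing theory \cite{Mes72}, this says that a slice transverse to the $\Gm$-orbits is a universal deformation at each closed point. For instance, $\bG$ is versal over $E_*$.

\begin{thm}\label{pdiv}
There are a finite graded $B$-algebra $\tilde B$, formally smooth over $\Z_p$, an action of $\mu$ with $\tilde B^\mu=B$, and a $\mu$-equivariant versal $p$-divisible group $\tilde\bG$ over $\tilde B$ with identity component $\bF$. For each $B'$, the ring $\tilde B\otimes_BB'$ is \'etale over $B'$, and $\tilde\bG\cong\bG$ over it.
\end{thm}

\subsection{The fibers of $\Psi$}

The isomorphism $\Psi^*\bF\cong\bF$ identifies the formal groups at all points of a fiber of $\Psi^k$. We may therefore divide all these points by the same subgroup $H$.

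\begin{lemma}\label{split}
\begin{enumerate}
\item The map $\Psi$ on $\Spec B'$ is the base change of $\Psi$ on $\Spec B$, and has degree $q$.
\item The tower of maps $\Psi^k$ over $\Spec B'$ is isomorphic to the tower of schemes $S_k$ of splittings of $\bG[p^k]\to\bG^\et[p^k]$.
\item Let $y,y'$ lie in the geometric generic fiber of $\Psi^k$, and let $H\subset\bF[p^k]$. Then $y/H=y'/H$ if and only if the corresponding splittings differ by a homomorphism into $H$. It makes no difference whether this equality is read on $B$ or on $B'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $B'/I$ is a graded field. By Lemma \ref{top}, it has a $p$-basis in common with the graded residue field of $B$ below it. This basis has two elements, and we may take one to be $v_h$. In both fields, the image of $\Psi$ is generated by $v_h$ and the $q$-th powers. So the claim holds modulo $I$, and it follows in general since $\Psi$ is finite flat.

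(2) A point of $S_k$ is a pair $(z,K)$ with $K\subset\bG_z$ a subgroup. As $\bG\to\bG/K$ is an isomorphism on identity components, the height $n$ operation $(z,K)\mapsto z/K$ extends by continuity to a map $S_k\to\Spec B'$. Likewise $\Psi_E$ extends to an automorphism of $B'$. Transitivity gives
\begin{equation}\label{diamond}
\Psi^k(z/K)=\Psi_E^k(z).
\end{equation}
From $z/K$ we recover $z$ by this formula. We then recover $K$ as the image of $\bG_{z/K}[p^k]$ in $\bG_{z/K}/\bF[p^k]\cong\bG_z$. Our map is thus a monomorphism between finite flat schemes of the same degree $q^k$, hence an isomorphism. Now use $\Psi_E^*\bG\cong\bG$. Under these identifications $\Psi$ sends $K$ to $pK$, again by transitivity.

(3) We have $(z/K)/H=z/(K+H)$. Two isogenies that deform the same power of Frobenius and have the same source and target are equal. So the equality over $B'$ means $K+H=K'+H$. Finally, $y/H$ and $y'/H$ lie in a common fiber of $\Psi^k$, and by (1) the points of a fiber are distinguished by $B$.
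\end{proof}

Let $Q=\Frac B$ and let $y$ be a geometric generic point of $\Spec B$. Let $\Sigma_y$ be the set of geometric points $y'$ with $\Psi^ky'=\Psi^ky$ for some $k$. Write $A_y\cong(\Q_p/\Z_p)^h$ for the group of torsion points of $\bF_y$.

\begin{defn}
A \Def{chart} at $y$ is a bijection $c\colon A_y\to\Sigma_y$ with $c(0)=y$ such that, for every finite subgroup $H$,
\[
c(a)/H=c(b)/H\iff a-b\in H.
\]
\end{defn}

\begin{lemma}\label{charts}
The charts at $y$ form a torsor under $\Z_p^\times$.
\end{lemma}

\begin{proof}
Lemma \ref{split} gives such a bijection on each $A_y[p^k]$, so a chart exists by compactness. Two charts differ by a permutation $\tau$ of $A_y$ with $\tau(0)=0$ and $\tau a-\tau b\in\langle a-b\rangle$ for all $a,b$. In particular $\tau a\in\langle a\rangle$. Suppose $\langle a\rangle\cap\langle b\rangle=0$, and write $\tau a-\tau b=\lambda(a-b)$. Then $\tau a=\lambda a$ and $\tau b=\lambda b$.

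Since $h\ge2$, we can pick two members $e_1,e_2$ of a basis of $A_y[p^k]$. The observation applies to the pair $(e_1,e_2)$. For any $a\in A_y[p^k]$, it also applies to one of $(a,e_1)$ and $(a,e_2)$. Hence $\tau$ is a scalar on $A_y[p^k]$.
\end{proof}

The definition of a chart refers only to $B$. So the Galois group of $Q$ permutes the charts, through a continuous character $\chi$ with values in $\Z_p^\times$. If $c$ is a chart at $y$, then its translates are charts at the other points of $\Sigma_y$, and $a\mapsto\Psi c(a/p)$ is a chart at $\Psi y$. We obtain an isomorphism $\Psi^*\chi\cong\chi$. We also obtain simply transitive actions of $\bF[p^k]\otimes\chi$ on the generic fibers of the $\Psi^k$, compatible as $k$ varies. All of this commutes with $\Gm$.

Over $B'$, the uniqueness of charts shows that $\chi$ is the character of the dual Tate module of $\bG^\et$, which is unramified. It also shows that the actions are the usual ones on the torsors $S_k$.

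\subsection{Construction of the group}

\begin{proof}[Proof of Theorem \ref{pdiv}]
\emph{Step 1: the cover.} Write $\chi=\chi_0\chi_1$, where $\chi_0$ takes values in $\mu$ and $\chi_1$ in the torsion-free group $1+2p\Z_p$. Both are unramified at the prime $(p)$, because this is so after the regular extension to $B'$.

Consider any other prime of height one. Its residue field is finitely generated over the fraction field of a $p$-complete Noetherian domain, so it contains only finitely many $p$-power roots of unity. The decomposition group acts on the inertia group $\hat\Z(1)$ by the cyclotomic character. The coinvariants therefore have finite $p$-part, and $\chi_1$ is trivial on inertia. By purity of the branch locus, $\chi_1$ is unramified on $\Spec B$. Put $\bF'=\bF\otimes\chi_1$.

Let $\tilde B$ be the normalization of $B$ in the $\mu$-torsor given by $\chi_0$. It is finite and graded, $\tilde B^\mu=B$, and $\Psi$ extends to it. Normalization commutes with regular base change, so $\tilde B\otimes_BB'$ is \'etale over $B'$.

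\emph{Step 2: the action.} Generically, $\bF'[p^k]$ acts simply transitively on the fibers of $\Psi^k\colon\Spec\tilde B\to\Spec\tilde B$. We claim that the coaction maps $\tilde B$ into $\tilde B\otimes_B\cO(\bF'[p^k])$. The target is finite projective over the normal ring $\tilde B$, so it suffices to check this at primes of height one. At a prime not containing $p$ the target is \'etale, hence normal, and the claim holds because $\tilde B$ is integral over the invariant subring $\Psi^k(\tilde B)$. At a prime containing $p$ it can be checked after flat base change to $B'$, where it holds by Lemma \ref{split}.

\emph{Step 3: freeness and smoothness.} The element $v_h$ is fixed by $\Psi$ modulo $I$, so the actions restrict to the curve
\[
\tilde C=\Spec\tilde B/(I,v_h-1).
\]
Comparison with the rings $B'$ shows that $\tilde C$ is smooth, and the actions are free, at every generic point. Let $O$ be the completed strict local ring of $\tilde C$ at a closed point. Over $O$ the group $\bF'$ is constant, by Lazard's theorem, with fiber $\bF_0$ say. Homomorphisms between constant $p$-divisible groups are rigid, so we get compatible actions of the $\overline\F_p$-group schemes $\bF_0[p^k]$ on $O$.

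Any compatible system of actions of these groups on a finite-dimensional vector space is trivial. Indeed, by Cartier duality it is a module over $\varinjlim_k\cO(\bF_0^\vee[p^k])$, with transition maps $[p]^*$. The dual $\bF_0^\vee$ is connected because $h\ge2$. So the augmentation ideal of this ring is nil and equals its own square. Its image in a finite-dimensional algebra is then zero.

It follows that $O$ has no invariant ideal $\mathfrak b$ that is primary to the maximal ideal. Otherwise the actions would be trivial on every $O/\mathfrak b^j$, and hence on $O$. Now consider the Fitting ideal defining the singular locus, and the ideal generated by the values of the derivation given by $\operatorname{Lie}\bF_0$. Both are invariant, the second because $\bF_0$ is commutative. Neither lies in a minimal prime. Since $\dim O=1$, both are the unit ideal.

Thus $\tilde C$ is smooth, and $\tilde B$ is formally smooth by a count of dimensions. Every nontrivial subgroup of $\bF_0$ contains the kernel of Frobenius, so the actions on $\tilde C$ are free. By homogeneity and completeness they are free on $\Spec\tilde B$. The invariants of $\bF'[p^k]$ are $\Psi^k(\tilde B)$, by normality. So $\Psi^k$ is an $\bF'[p^k]$-torsor.

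\emph{Step 4: the group.} These compatible torsors define an extension of $\Q_p/\Z_p$ by $\bF'$. Let $\tilde\bG$ be its twist by $\chi_1^{-1}$. It is $\mu$-equivariant, with $\mu$ acting by scalars on the \'etale quotient. By Lemma \ref{split}(2), it agrees with $\bG$ over $\tilde B\otimes_BB'$.

It remains to prove versality. The universal deformation of $\bF_0\times\Q_p/\Z_p$ has as parameters $p,v_1,\dots,v_{h-1}$ and the class of the extension, which is a point of the formal group. So we must show that the class $f\in\bF_0(O)$ is a uniformizer of $O$. The torsor of splittings of the $p$-torsion has ring $O[[x]]/([p](x)-f)$, which is regular only if $f$ is a uniformizer. But this torsor is $\Psi$, whose source $\tilde C$ is smooth.
\end{proof}

\section{The period connection}\label{period}

Let $\eps$ be the Euler vector field, which multiplies functions of weight $j$ by $j$.

\begin{defn}
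A \Def{cone structure} is a flat, torsion-free, $\Gm$-invariant connection $\nabla$ on the tangent bundle such that $\nabla_\xi\eps=-\xi$ for all $\xi$.
\end{defn}

Over $\C$, this amounts to local coordinates of weight $-1$ that are well defined up to a linear change. A versal $p$-divisible group gives a cone structure through the isomorphism \eqref{KS}, which sends $\eps$ to $-e$. We thus have cone structures on $B_n$, on $E_*$, and on the rings $\tilde B$. On $E_*$ the flat coordinates are the periods of \cite{GH94}. An isogeny induces a horizontal isomorphism on $\mathbb D[1/p]$, so the operations $y\mapsto y/H$ preserve the cone structure of $E_*$.

To pass from the completions to $Y$ we use a theorem of Faltings \cite{Fal80}. Let $A$ be a complete local Noetherian domain, and let $J$ be a proper ideal generated by at most $\dim A-2$ elements. Then every meromorphic function on the formal completion of the punctured spectrum of $A$ along $J$ belongs to $\Frac A$.

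\begin{lemma}\label{rational}
Let $\delta\in B_{n-1}$ be homogeneous and nonzero at the generic points of $\Spec B_{n-1}/I_{n-1}$. Suppose that two elements of $B_n$ and $B_{n-1}[\delta^{-1}]$, of the same weight, have the same image in every $B'_{n-1}$. Then they come from an element $\gamma\in\Frac M$. If $\delta=1$, then $\gamma\in M$.
\end{lemma}

\begin{proof}
Let $J=(p,x_1,\dots,x_{n-2})$. Choose a homogeneous $g\in M$ of positive weight with no zero on $Z_n$ that vanishes at the finitely many zeros of $\delta$ on $Z_{n-1}\setminus Z_n$. Formal gluing at $Z_n$, modulo each power of $J$, gives an element $\gamma\in M[g^{-1}]^\wedge_J$. Together with the element of $B_{n-1}[\delta^{-1}]$, it defines a meromorphic function on the completion of $Y$ along $J$.

The ring $A=\prod_jM_j$ is a complete normal local domain of dimension $n+1$, and $J$ has $n-1$ generators. By Faltings's theorem, $a\gamma=b$ for some $a,b\in A$ with $a\ne0$. Taking a homogeneous component gives $\gamma\in\Frac M$. Every divisor of $X$ meets $Z_{n-1}$, so if $\delta=1$ then $\gamma$ has no poles.
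\end{proof}

\begin{thm}\label{conn}
There are a rational cone structure $\nabla$ on $Y$ and a divisor $\Delta=\sum(1-1/e_i)D_i$ on $Y[1/p]$, with each $e_i$ dividing $|\mu|$, such that the following hold.
\begin{enumerate}
\item The connection is regular on $Y[1/p]$ outside the support $D$ of $\Delta$. It becomes regular at the generic point of $D_i$ after extracting an $e_i$-th root of a local equation.
\item For every $t$, the operations $y\mapsto y/H$ on $\Spec B_t[1/p]$ are generically \'etale and preserve $\nabla$.
\item On $\Spec B_t[1/p]$, the ramification divisor of $\Psi^k$ is $\Psi^{k*}\Delta-\Delta$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the Christoffel symbols of the cone structures on $B_n$ and on the $\tilde B$, in the coordinates $x_1,\dots,x_n$. Multiply them by a homogeneous element of $M$ that vanishes to high order where these coordinates are not \'etale. The former then lie in $B_n$. The latter are $\mu$-invariant, and their remaining poles lie on the branch locus of $\tilde B$ over $B$. So they lie in $B_{n-1}[\delta^{-1}]$ for some $\delta$ as in Lemma \ref{rational}. They agree over each $B'_{n-1}$ by Theorem \ref{pdiv}. The lemma therefore produces $\nabla$.

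(1) The polar locus of $\nabla$ is a $\Gm$-invariant divisor. The closure in $X$ of any of its components meets $Z_{n-1}$. It cannot meet $Z_n$, as $\nabla$ is regular on $B_n$. So some $\tilde B$ has a prime of height one over this component, and $\nabla$ is regular there. Take $e_i$ to be the ramification index.

(2) Both assertions can be checked after the flat extensions $B_t\to B'_t$. There they follow from the case of $E_*$ by Proposition \ref{ops}(2).

(3) Let $\alpha$ be a local generator of $\Omega^n_Y$, and write $\nabla\alpha=\eta\otimes\alpha$. By (1), the form $\eta$ has logarithmic poles with residue divisor $\Delta$. If $\Psi^{k*}\alpha=\phi\,\alpha'$ for another local generator $\alpha'$, then (2) gives $\Psi^{k*}\eta=d\log\phi+\eta'$. Now take residues.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We now work over $\C\cong\overline\Q_p$. Theorem \ref{conn} describes $\nabla$ in codimension one. The remaining difficulty lies at the singular points of $D$, about which we know nothing so far.

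\subsection{Reduction to the key property}

Fix a component $Y_1$ of $Y_\C$. The holonomy group of $\nabla$ on $Y_1\setminus D$ is a finitely generated subgroup of $GL_n(\C)$. It therefore has a normal subgroup of finite index which is neat, so that no element of it has a nontrivial root of unity as an eigenvalue. Let $Y'$ be the normalization of $Y_1$ in the corresponding Galois cover. The $\Gm$-action lifts to $Y'$, because the flat coordinates have integral weight. The quotient $X'=Y'/\Gm$ is a normal projective variety.

The holonomy around $D_i$ has order exactly $e_i$, so $Y'$ is ramified to order $e_i$ there. Consequently $Y'$ is smooth, and $\nabla$ is regular, on an open set whose complement has codimension at least two. On this set $\Gm$ acts freely, since an element of a stabilizer would be an eigenvalue of the holonomy. Let $U\subset X'$ be its image.

Let $\omega$ be the line bundle on $U$ whose sections are the functions of weight one. It extends to an ample $\Q$-line bundle on $X'$. The tangent bundle of $Y'$ descends, by parallel transport along the orbits, to a flat bundle $\cH$ of rank $n$ on $U$. The map $f\mapsto f\eps$ embeds $\omega$ in $\cH$, and $\nabla$ induces an isomorphism
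\[
\theta\colon T_U\xrightarrow{\ \sim\ }\Hom(\omega,\cH/\omega).
\]

Choose a resolution $\pi\colon\tilde X\to X'$ which is an isomorphism over $U$, and for which $\Xi=\tilde X\setminus U$ is a simple normal crossings divisor. Regularity of a connection can be tested at the boundary divisors of any normal compactification \cite[II.4.1]{Del70}. As $X'$ has none, $\cH$ has regular singularities.

Next, consider a local system on the complement of a divisor in a complex manifold. If it is quasi-unipotent at the general points of the divisor, then it is quasi-unipotent along every disc \cite[Theorem 3.1]{Kas81}. We apply this to $(Y_1,D)$. By neatness, the monodromy of $\cH$ around $\Xi$ is unipotent.

Let $\bar\cH$ be Deligne's extension of $\cH$ to $\tilde X$. Its rational Chern classes vanish \cite[Appendix B]{EV86}. After further blowing up, $\omega$ extends to a subbundle $\bar\omega\subset\bar\cH$. The following key property is proved in the next subsection.

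\begin{prop}\label{key}
The two extensions of $\omega$ agree: $\bar\omega=\pi^*\omega$ as $\Q$-line bundles.
\end{prop}

\begin{proof}[Proof of Theorem A]
\emph{Step 1: stability.} The canonical divisor of $Y'$ is the pullback of $K_Y+\Delta$, so $K_{X'}$ is $\Q$-Cartier. The determinant of $\theta$ gives
\[
K_{\tilde X}+\Xi=n\bar\omega-\det\bar\cH+(\text{an effective exceptional divisor}).
\]
Here $\det\bar\cH$ is numerically trivial. By Proposition \ref{key} and the negativity lemma, $n\bar\omega-\det\bar\cH=\pi^*K_{X'}$. Thus $X'$ is log canonical, and $K_{X'}\equiv n\omega$ is ample.

The tangent sheaf of such a variety is semistable with respect to its canonical class \cite[Theorem A]{Gue16}. Hence all nonzero subsheaves of $\bar\cH/\bar\omega$ have $\pi^*\omega$-slope at most $-\omega^{n-1}/(n-1)$. Their degrees with respect to any fixed product of nef classes are bounded above. So all their slopes remain negative for an ample class close to $\pi^*\omega$.

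Regard $\bar\omega\oplus\bar\cH/\bar\omega$ as a logarithmic Higgs bundle with field $\theta$. A $\theta$-invariant subsheaf of rank less than $n$ lies in the second summand. This Higgs bundle is therefore stable.

\emph{Step 2: the period map.} A stable logarithmic Higgs bundle with vanishing rational Chern classes has a pluriharmonic metric adapted to the trivial parabolic structure, unique up to a scalar \cite[Theorem 1.4]{Moc06}. Uniqueness makes our two summands orthogonal. As in \cite{Sim88}, we get a complex variation of Hodge structure on $U$ with group $U(n-1,1)$. Its period map goes to the ball $\mathbb B$ of negative lines and has differential $\theta$, so it is \'etale. It pulls the tautological line bundle back to $\omega$. The residues of $\theta$ are nilpotent, so the local monodromies are unipotent, and $\bar\omega$ is the canonical extension of the Hodge line \cite{Sim90}.

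Let $\Xi^\infty$ be the union of the components of $\Xi$ with nontrivial monodromy. The variation extends to $\tilde X\setminus\Xi^\infty$. Near a point of $\Xi^\infty$, with branches $s_i=0$, the nilpotent orbit theorem \cite{Sch73,Den23} provides Siegel coordinates $\mathbb B=\{\operatorname{Im}z>|w|^2\}$ in which the period map reads
\[
z=\sum_ia_i\frac{\log s_i}{2\pi\sqrt{-1}}+(\text{holomorphic}),\qquad w=(\text{holomorphic}),\qquad a_i>0.
\]
Moreover, the vector $(z,w,1)$ generates $\bar\omega$. In particular, $\rho=\operatorname{Im}z-|w|^2$ tends to infinity along $\Xi^\infty$.

The point at infinity of these coordinates is determined by the monodromy. So the local generators $(z,w,1)$ differ by constants, and $\bar\omega$ is flat near $\Xi^\infty$. Since $\bar\omega=\pi^*\omega$ and $\omega$ is ample, $\pi(\Xi^\infty)$ is finite. Let $X^\circ$ be its complement in $X'$.

Suppose that an irreducible curve is contracted by $\pi$ and does not lie in $\Xi^\infty$. The Hodge line has degree zero on it, so the period map is constant on it. Hence the curve does not meet $\Xi^\infty$. The fibers of $\pi$ are connected, and so $\pi^{-1}(X^\circ)=\tilde X\setminus\Xi^\infty$.

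\emph{Step 3: smoothness.} Over $X^\circ$ the Higgs field has no poles, so the computation in Step 1 shows that $X^\circ$ has canonical singularities. A resolution of such a singularity is simply connected over a small neighborhood \cite{Tak03}. The period map therefore descends to a single-valued map near each $x\in X^\circ$.

The coordinate vector fields of $\mathbb B$ lift to $U$, and by normality they extend to commuting derivations of $\cO_{X',x}$. Taylor expansion along them is a surjection from $\hat\cO_{X',x}$ to the completed local ring of $\mathbb B$, left inverse to the pullback. Both rings are domains of dimension $n-1$, so it is an isomorphism. Thus $X^\circ$ is smooth, and the period map makes it a complex hyperbolic manifold.

\emph{Step 4: completeness.} Let $x\in\pi(\Xi^\infty)$, and let $\sigma$ generate some power $\omega^m$ near $x$. In each Siegel chart write $\sigma=g\cdot(z,w,1)^{\otimes m}$, with $g$ holomorphic and nowhere zero. Along a component $\Xi_i$, the normalization $a_i=1$ makes $\log|g|$ a well-defined pluriharmonic function. It is constant because $\Xi_i$ is compact.

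We may therefore rescale the charts so that $|g|=1$ along the whole of $\pi^{-1}(x)$. Then $\rho$ is single-valued near $x$. Its logarithm is a Busemann function, so it is Lipschitz, and it tends to infinity at $x$. Hence $X^\circ$ is complete. Its volume is finite by the Schwarz lemma. We conclude that $X^\circ=\Gamma'\backslash\mathbb B$ for a lattice $\Gamma'\subset U(n-1,1)$, with $\omega$ the tautological bundle.

\emph{Step 5: descent.} The points of $\pi(\Xi^\infty)$ are singular, as there is nontrivial monodromy near them. So the Galois group of $Y'\to Y_1$ acts on $(X^\circ,\omega)$. It acts by isometries on $X^\circ$, and thus changes the logarithm of the metric on $\omega$ by pluriharmonic functions. These are constant, because $X'\setminus X^\circ$ has codimension at least two, and they vanish because the group is finite.

The lifts of this action to the cone of negative vectors therefore form a lattice $\Gamma_1\subset U(n-1,1)$ containing $\Gamma'$. By normality, the functions of weight $j$ on $Y_1$ are the invariant holomorphic sections of $\omega^j$ over $X^\circ$. That space is $\mathcal A_j(\Gamma_1)$.
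\end{proof}

\subsection{Proof of the key property}

An \Def{arc} will mean a map $\gamma\colon\Spec\C[[s^{1/N}]]\to Y_\C$, for some $N$, whose image is not contained in $D$. Orders of vanishing are measured with respect to $s$. For $N$ sufficiently divisible, the connection on $\gamma^*T_Y[s^{-1}]$ has a unique lattice with a logarithmic pole and nilpotent residue. Let $b(\gamma)$ be the order of $\gamma^*\eps$ with respect to that lattice. It depends only on the pullbacks of $\nabla$ and $\eps$.

Equivalently, $b(\gamma)$ is the intersection number of a lift of $\gamma$ with the exceptional $\Q$-divisor $\bar\omega-\pi^*\omega$. Let $V\subset Y_\C$ be the set of centers of arcs with $b\ne0$. On each component it is the cone over the image of the support of that divisor. So $V$ is closed, $\Gm$-invariant, and of codimension at least two, and it is defined over $\Q_p$ by its first description. There is a constant $c$ such that
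\begin{equation}\label{bound}
|b(\gamma)|\le c\cdot\ord_\gamma(I_V)
\end{equation}
for all arcs, where $I_V$ is the ideal of $V$. At a point of $V$, an arc with $b\ne0$ can be chosen outside any given proper closed subscheme of the formal neighborhood. We have to show that $V$ is empty.

A point of $Y(\overline\Q_p)$ whose specialization in $X$ has height $t$ is a point of $\Spec B_t[1/p]$, with the same completed local ring. Let $V_t$ denote the preimage of $V$ in that scheme.

\begin{lemma}\label{invariant}
If $y\in V_t$, then $y/H\in V_t$ for every finite subgroup $H\subset\bF_y$. Furthermore, $\Psi^{-1}(V_t)=V_t$.
\end{lemma}

\begin{proof}
By Theorem \ref{conn}(2), the operations preserve $b$ on those arcs that they do not carry into $D$. Arcs lift along the finite \'etale maps from $\Sub_r(\bF)[1/p]$, and along the finite flat map $\Psi$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
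Suppose that $V$ is not empty. We first show that $V_1$ is not empty. Otherwise $v_1$ would be nilpotent modulo $p$ on the closure of $V$. The valuation of $v_1(\bF_y)$ would then be bounded away from zero for $y\in V$. This contradicts Lemmas \ref{invariant} and \ref{escape}.

Now let $\Psi$ be the height one operation. By Proposition \ref{ops}(3), it reduces to the Frobenius on the slice $v_1=1$ of $\Spec B_1/p$. That slice is smooth of dimension $n-1$, so $\Psi^k$ has degree $p^{k(n-1)}$.

By Lemma \ref{invariant}, for sufficiently divisible $k$ each irreducible component $W$ of $V_1$ is its own preimage under $\Psi^k$. The closure of $W$ meets the slice in a scheme of dimension less than $n-1$. By Nakayama's lemma, the coordinate ring of this closure is generated over $\Psi^k$ by $O(p^{k(n-2)})$ elements. For large $k$, the degree of $\Psi^k$ on $W$ is therefore smaller than its total degree, and $\Psi^k$ is ramified along $W$.

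Fix a power $\Phi$ of $\Psi$ whose ramification divisor $\Ram(\Phi)$ contains $V_1$. Choose an arc $\gamma_0$ centered on $V_1$ with $b(\gamma_0)\ne0$, and choose successive lifts $\gamma_j$ with $\Phi\gamma_j=\gamma_{j-1}$. These are arcs, since $\Phi(D)\subset D$ by Theorem \ref{conn}(3). They all satisfy $b(\gamma_j)=b(\gamma_0)$. The same part of Theorem \ref{conn} gives
\[
\ord_{\gamma_j}(I_V)\le\gamma_j\cdot\Ram(\Phi)=\gamma_{j-1}\cdot\Delta-\gamma_j\cdot\Delta.
\]
The sum of the right-hand sides over all $j$ is at most $\gamma_0\cdot\Delta$, so $\ord_{\gamma_j}(I_V)$ tends to zero. By \eqref{bound} we get $b(\gamma_0)=0$, a contradiction.
\end{proof}

\section{Arithmeticity and polynomial rings}\label{appl}

Formula \eqref{diamond} expresses the quotients by \'etale subgroups through two operations, one of height $n-1$ and one of height $n$. If the latter is defined on all of $Y$, this produces global Hecke correspondences.

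\begin{proof}[Proof of Theorem B]
The height $n$ operation $\Psi$ preserves $M$, by the hypothesis and normality. It is an automorphism of $B_n$, and $B_n/M$ is torsion-free. So it restricts to an automorphism $\sigma$ of $M$. This preserves $Z_n$, and it preserves $Z_{n-1}$ because it does so near $Z_n$. Hence $\sigma$ extends to $B_{n-1}$, compatibly with $\Psi_E$ on each $B'_{n-1}$.

For a homogeneous $f\in M$, consider the monic polynomial
\[
\prod_{|H|=p}\bigl(T-f(y/H)\bigr)\in B_n[T].
\]
Over $B'_{n-1}$ we have $\Sub_1(\bG)=\Sub_1(\bF)\sqcup S_1$, and the polynomial factors accordingly. The first factor is the analogous polynomial over $B_{n-1}$. By \eqref{diamond}, the second is obtained by applying $\sigma$ to the characteristic polynomial of $f$ for the finite flat map $\Psi\colon B_{n-1}\to B_{n-1}$. Lemma \ref{rational} shows that the product has coefficients in $M$.

By induction on the order of $H$, the function $f(y/H)$ is integral over $M$ for every finite $H\subset\bG$. Enlarging $H$ to some $\bG[p^k]$ shows conversely that $M[1/p]$ is integral over the $\Q_p$-algebra generated by these functions. So the pairs $(y,y/H)$ lie on algebraic correspondences of $Y[1/p]$, finite over both factors, which preserve $\nabla$.

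In flat coordinates, such a correspondence is locally a union of graphs of linear maps. It is therefore \'etale as a correspondence of orbifolds, and its components over $\C$ come from automorphisms of $\mathbb B$ that commensurate the lattices.

A nonarithmetic lattice in $PU(n-1,1)$ has finite index in its commensurator \cite[Chapter IX]{Mar91}. If some $\Gamma_i$ had nonarithmetic image, only finitely many such correspondences would start from the $i$-th component of $X_\C$. Take a point $y$ of that component which specializes to $Z_n$. By Lemma \ref{escape}, the points $y/H$ form an infinite subset of $X_\C$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary C]
We have $m=n$ by Lemma \ref{top}. Let $w_i$ be the weight of $y_i$, and let $\bar\Gamma\subset PU(n-1,1)$ be the image of the lattice of Theorem A. Normalize the Haar measure so that the compact form has volume one. By the proportionality principle \cite{Mum77}, the covolume of $\bar\Gamma$ is the degree of $\omega$ on the weighted projective space $X_\C$, namely
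\[
\frac{\gcd(w_1,\dots,w_n)}{w_1\cdots w_n}\le\frac1{\max_iw_i}.
\]
For fixed $n$, the covolumes of lattices in $PU(n-1,1)$ have a positive lower bound \cite{KM68}. This bounds the $w_i$.

Under the hypothesis of Theorem B, the lattice $\bar\Gamma$ is arithmetic and has covolume at most one. By \cite[Theorem A]{BP89}, only finitely many absolutely almost simple groups of absolute rank at least two, over all number fields, have such an arithmetic subgroup. This bounds $n$.
\end{proof}

\end{document}
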